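\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\Av}{\mathcal A}
\newcommand{\eps}{\epsilon}
\newcommand{\curl}{\nabla\times}
\newcommand{\reach}{\rightsquigarrow}
\newcommand{\dif}{\,\mathrm d}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{Rem}[thm]{Remark}

\title[Helicity is the only invariant of the ideal limit]{Taylor Relaxation on Bounded Domains: Helicity Is the Only Invariant of the Ideal Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
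Taylor's theory of plasma relaxation rests on two assertions: magnetic helicity survives the limit of vanishing resistivity $\eps\to0$, and the other invariants of a frozen-in field do not. The first is a known theorem. We prove the second for the resistive induction equation on any smooth bounded domain. A continuous path of finite-energy magnetic fields is a strong limit, uniformly in time, of smooth solutions with bounded Ohmic dissipation if and only if its helicity and its fluxes are constant. The driving velocities, which depend on $\eps$, can be chosen to tend to zero uniformly, the dissipation can be made to vanish, and any time much longer than $|\log\eps|$ suffices. In particular, every magnetic field can be steered to a Taylor state with no supply of energy in the limit. The proof combines an explicit reconnection mechanism with Banyaga's theorem on commutators of area-preserving maps.
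\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

This paper has three goals: (i) to determine all evolutions of a magnetic field that occur in the limit of vanishing resistivity, (ii) to deduce that helicity and the fluxes through the handles of the domain are the only quantities conserved in this limit, and (iii) to obtain both from an $H$-principle for the unique smooth solutions of the induction equation, valid at every instant of time.

\subsection{Taylor's conjecture}
Let $\Omega\subset\R^3$ be a smooth bounded domain with perfectly conducting walls. A magnetic field carried by an incompressible fluid of resistivity $\eps>0$ obeys
\begin{equation}\label{ind}\tag{induction}
\begin{aligned}
&\partial_tB=\curl(u\times B)+\eps\Delta B,\quad \nabla\cdot u=\nabla\cdot B=0&&\text{in }\Omega,\\
&u\cdot n=B\cdot n=0,\quad(\curl B)\times n=0&&\text{on }\partial\Omega.
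\end{aligned}
\end{equation}
Write $L^2_\sigma$ for the solenoidal fields in $L^2(\Omega)$ tangent to the boundary, and $\EE(B)=\frac12\int|B|^2$ for the energy. All velocities below are smooth. Thus each datum in $L^2_\sigma$ has a unique solution, which is smooth for $t>0$.

Let $P$ be the orthogonal projection onto the curl-free fields in $L^2_\sigma$. It records the \emph{fluxes} through the handles of $\Omega$, and it vanishes if $\Omega$ is simply connected. Let $H_0(\mathrm{curl})$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|a\|_{L^2}+\|\curl a\|_{L^2}$. By \cite[Theorem 3.17]{ABDG}, $B-PB=\curl A$ for a potential $A\in H_0(\mathrm{curl})$ depending linearly and boundedly on $B\in L^2_\sigma$. The \emph{magnetic helicity}
\[
\HH(B):=\int_\Omega A\cdot(B+PB)\dif x
\]
does not depend on the choice of $A$ and is continuous on $L^2_\sigma$. It satisfies
\begin{equation}\label{hel}
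\HH(B+\curl a)-\HH(B)=\int_\Omega a\cdot(2B+\curl a)\dif x,\qquad a\in H_0(\mathrm{curl}).
\end{equation}
Along a solution of \eqref{ind}, $PB$ is constant and $\frac{\mathrm d}{\mathrm dt}\HH=-2\eps\int B\cdot\curl B$. Hence, for $0\le t\le T$,
\begin{equation}\label{berger}
|\HH(B(t))-\HH(B(0))|\le2\sqrt{\eps T}\,\sup_{[0,T]}\|B\|_{L^2}\Big(\eps\int_0^T\!\!\int_\Omega|\curl B|^2\Big)^{1/2}.
\end{equation}
The quantity in the last parentheses is the \emph{Ohmic dissipation}.

For $\eps=0$ the field is frozen into the fluid, and there are infinitely many further invariants. Examples are the helicity, volume and knot type of every closed flux tube. Taylor \cite{Tay} conjectured that a small resistivity, together with irregular motion, destroys all of them and spares only the total helicity and the fluxes. The field is then free to relax to a minimizer of energy at given helicity, which is a Beltrami field \cite{Wol}.

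The survival of helicity goes back to Berger's estimate \eqref{berger}, see \cite{Ber}. It was proved for ideal limits of Leray--Hopf solutions of magnetohydrodynamics (MHD) by Faraco and Lindberg \cite{FL}; see also \cite{FLMV}.

Much less is known about the claim that nothing else survives. Kudryavtseva \cite{Kud} and Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT} characterized helicity among ideal invariants having a regular derivative. This leaves out invariants such as the asymptotic crossing number, which obstructs ideal relaxation even at zero helicity \cite{FH}. Additional topological constraints on resistive relaxation have also been proposed \cite{YHW}. Rigorous examples of reconnection were given in \cite{CCL}. Weak solutions of ideal MHD that lose energy at constant nonzero helicity were constructed in \cite{FLS}; see \cite{EPP,GS} for H\"older continuous solutions. To our knowledge, the set of all ideal limits had not been identified.

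\subsection{The ideal limit}
Fix times $T_\eps$ such that
\[
T_\eps/|\log\eps|\to\infty,\qquad\eps T_\eps\to0\qquad\text{as }\eps\to0.
\]
The second condition says that we stop long before the resistive time. The first allows anything just above the logarithmic time scale of Petschek's fast reconnection \cite{Pet}.

\begin{defi}[Ideal limits]
A path $\bar B\in C([0,1];L^2_\sigma)$ is an \emph{ideal limit} if, for all small $\eps$, there are solutions $(u^\eps,B^\eps)$ of \eqref{ind} on $[0,T_\eps]$, with $|u^\eps|\le1$ and uniformly bounded Ohmic dissipation, such that
\[
\lim_{\eps\to0}\ \sup_{0\le s\le1}\|B^\eps(sT_\eps)-\bar B(s)\|_{L^2}=0.
\]
\end{defi}

\begin{thm}[Characterization of ideal limits]\label{main}
A path $\bar B\in C([0,1];L^2_\sigma)$ is an ideal limit if and only if $\HH(\bar B(s))$ and $P\bar B(s)$ are constant. In that case the solutions can be chosen so that
\begin{equation}\label{vanish}
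\|u^\eps\|_{L^\infty_{t,x}}\to0,\qquad\eps\int_0^{T_\eps}\!\!\int_\Omega\big(|\nabla u^\eps|^2+|\curl B^\eps|^2\big)\to0.
\end{equation}
\end{thm}

\begin{cor}[No other invariants]\label{only}
A function on $L^2_\sigma$ is constant along every ideal limit if and only if it is a function of $\HH(B)$ and $PB$.
\end{cor}

No regularity of the function is assumed here.

\begin{cor}[Taylor relaxation]\label{relax}
Let $\Omega$ be simply connected and $B^\circ\in L^2_\sigma$. There is an ideal limit with nonincreasing energy that starts at $B^\circ$ and ends at a Beltrami field minimizing $\EE$ on $\{\HH=\HH(B^\circ)\}$. For any viscosity $0\le\nu\le\eps$, the pairs $(u^\eps,B^\eps)$ solve the MHD system with a body force whose work over every time interval is at most $o(1)$.
\end{cor}

These three statements are proved in Section~\ref{sec:proofs}.

\subsection{The $H$-principle}
Theorem~\ref{main} follows from a quantitative statement.

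\begin{thm}[$H$-principle]\label{hp}
Let $\bar B\in C([0,1];L^2_\sigma)$ have constant helicity and fluxes, with $\bar B(s)\not\equiv0$ for every $s$, and let $\delta>0$. There are $B^\circ\in L^2_\sigma\cap C^\infty(\Omega)$ and $C\ge1$ with the following property. Whenever $0<\eps\le\frac12$ and $C|\log\eps|\le T\le(C\eps)^{-1}$, there is a solenoidal $u\in C_c^\infty((0,T)\times\Omega)$ such that the solution of \eqref{ind} with datum $B^\circ$ satisfies
\[
\sup_{0\le s\le1}\|B(sT)-\bar B(s)\|_{L^2}+\|u\|_{L^\infty_{t,x}}+\eps\int_0^T\!\!\int_\Omega\big(|\nabla u|^2+|\curl B|^2\big)\le\delta.
\]
If $\bar B(0)$ is smooth in $\Omega$ with isolated zeros, one may take $B^\circ=\bar B(0)$.
\end{thm}
\begin{proof}
See Section~\ref{sec:proofs}.
\end{proof}

Our starting point is the $H$-principle of Del Nin, Faraco, Lindberg and Mengual \cite{DFLM}. They approximate an arbitrary smooth path by weak solutions of \eqref{ind}, driven by a single velocity that lies in $L^1_tW^{1,p}$ for all $p<\infty$. Those solutions need not be unique or conserve helicity, and the approximation fails on a small set of times. The authors ask for schemes that conserve helicity and avoid such bad times. Theorem~\ref{hp} has both properties, concerns the unique solution, and is sharp by \eqref{berger}.

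\begin{Rem}
We indicate the scope of these results.
\begin{enumerate}
\item Our velocity depends on $\eps$, as it does in MHD. The results therefore differ in kind from fast dynamo theorems such as \cite{DFLM,CSV}, where it is fixed.
\item The flow is driven. We show that no conservation law of \eqref{ind} prevents Taylor relaxation, even when the stirring supplies no energy. We do not claim that an unforced plasma must relax.
\end{enumerate}
\end{Rem}

\noindent\textbf{Organization of the paper.} Section~\ref{sec:blocks} introduces the building blocks and outlines the scheme. Section~\ref{sec:planar} treats planar fields, Section~\ref{sec:local} local changes of a general field, and Section~\ref{sec:global} whole paths. Section~\ref{sec:real} passes to \eqref{ind}. The main results are assembled in Section~\ref{sec:proofs}, and Section~\ref{sec:end} lists open questions.

\section{Building blocks and scheme}\label{sec:blocks}

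We write $x=(x',x_3)$, $B=(B',B_3)$ and $\nabla^\perp\psi=\curl(\psi e_3)$. The ball of radius $M$ about the origin is $D_M$. For a volume-preserving map $\Phi$, put $\Phi_*B=(D\Phi\,B)\circ\Phi^{-1}$. We use a fast variable $\xi\in\T=\R/2\pi\mathbb Z$, denote the average over $\T$ by $\langle\cdot\rangle$, and set
\[
\nabla_\lambda=(\partial_1,\partial_2,\partial_\xi+\lambda\partial_3).
\]

\subsection{Moves and chains}

\begin{defi}[Moves]
Let $B$ be smooth and solenoidal near a compact set $K$. There are two kinds of \emph{moves supported in $K$}.

(i) An \emph{ideal move} is the flow $\Phi_t$ of a smooth solenoidal velocity compactly supported in $(0,1)\times K$. Its \emph{outcome} is $\Phi_{1*}B$, its \emph{size} is $\sup_t\|\Phi_{t*}B\|_{L^\infty(K)}$, and its \emph{cost} is zero.

(ii) A \emph{layered move} requires that $B_3=0$ near $K$ in some Cartesian frame. It consists of a number $\kappa>0$ and a smooth field $U(t,x,\xi)$, compactly supported in $(0,1)\times K\times\T$, with $\nabla_0\cdot U=0$, $U'$ even in $\xi$, and $U_3$ odd in $\xi$. Let $F$ solve
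\begin{equation}\label{cell}
\partial_tF+U\cdot\nabla_0F-F\cdot\nabla_0U=\kappa\,\partial_\xi^2F,\qquad F(0)=(B',0).
\end{equation}
The \emph{outcome} is $(\langle F'(1)\rangle,B_3)$, the \emph{size} is the supremum of $|F'|$ on $[0,1]\times K\times\T$, and the \emph{cost} is
\begin{equation}\label{cost}
\kappa\int_0^1\!\!\int_K\big\langle|\partial_\xi F'|^2+|\partial_\xi U'|^2\big\rangle+\frac12\int_K\big\langle|F'(1)-\langle F'(1)\rangle|^2\big\rangle.
\end{equation}
\end{defi}

In both cases the outcome equals $B$ outside $K$ and is solenoidal. For (ii), observe that $\nabla_0\cdot F$ solves the scalar advection--diffusion equation and initially vanishes near $K\times\T$, so it does not change. The outcome, size and cost of a fixed move depend continuously on $B$ in $C^\infty$.

A \emph{chain} is a finite sequence of moves, each applied to the outcome of the previous one. Its size is the largest of their sizes, and its cost is the sum of their costs.

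\begin{defi}
We write $B\reach B^*$ \emph{with bound $M$} if there are chains starting at $B$, supported in $D_M$ and of size at most $M$, whose costs tend to zero and whose outcomes tend to $B^*$ in $C^\infty$. We write $B\reach B^*$ if this holds for some $M$.
\end{defi}

We do not claim that $\reach$ is transitive. However, it can be preceded or followed by an ideal move, and chains with disjoint supports can be performed in succession. Rigid motions, dilations and multiplication of the field by a constant take chains to chains.

\begin{prop}[Realization of chains]\label{real}
Let $B^{(0)},\dots,B^{(J)}\in L^2_\sigma\cap C^\infty(\Omega)$ be the successive fields of a chain whose $j$-th move has support $K_j\subset\Omega$ and size $M_j$. Let $0=s_0<s_1<\dots<s_{J+1}=1$. There is $C_0$ such that, for small $\eps$ and $T=C_0|\log\eps|$, there are uniformly bounded solenoidal fields $u^\eps\in C_c^\infty((0,T)\times\Omega)$ whose solutions with datum $B^{(0)}$ satisfy
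\begin{gather*}
\limsup_{\eps\to0}\ \max_{0\le j\le J}\ \sup_{s_j\le s\le s_{j+1}}\|B^\eps(sT)-B^{(j)}\|_{L^2}\le4\max_jM_j|K_j|^{1/2},\\
\limsup_{\eps\to0}\ \eps\int_0^T\!\!\int_\Omega\big(|\nabla u^\eps|^2+|\curl B^\eps|^2\big)\le2\,(\text{cost of the chain}).
\end{gather*}
\end{prop}
\begin{proof}
See Section~\ref{sec:real}.
\end{proof}

\subsection{The scheme}
It remains to follow a given path by a cheap chain. If the field is tangent to horizontal planes, thin layers of fluid can slide over one another without amplifying it. Resistivity then averages the layers, and this reconnects field lines. The averaging becomes cheap if one first weakens the field by squeezing a thin slab. These planar operations suffice to exchange the order of two braids on the same bundle of field lines, which creates their commutator. By Banyaga's theorem, commutators generate every braid of zero helicity. This gives all small local changes that preserve helicity, and a corrugation argument reduces a general path to such changes.

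Several ingredients have older roots. Alternating stirring with resistive pauses goes back to Backus \cite{Bac}. Families of layers with mean Jacobian one occur in Brenier's generalized flows \cite{Bre}. Lowering the energy by squeezing recalls Freedman's solution of the Sakharov--Zeldovich problem \cite[Chapter III]{AK}. The relation between helicity and the Calabi invariant is due to Gambaudo and Ghys \cite{GG}. The corrugation is a step of Gromov's convex integration \cite{Gro}.

\section{Planar reconnection}\label{sec:planar}

Let $W'\subset\R^2$ be an open set with bounded complement that contains the strip $\{|x_2|<2\}$, and put $W=W'\times\R$.

\begin{prop}\label{planar}
Let $\psi_0,\psi_1\in C^\infty(\R^3)$ equal $x_2$ outside a compact set. Suppose that $\psi_1-\psi_0\in C_c^\infty(W)$ and that $\partial_2\psi_0,\partial_2\psi_1>0$ for $|x_2|>1$. If $b$ is smooth, solenoidal and zero in $W$, then
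\[
\nabla^\perp\psi_0+b\ \reach\ \nabla^\perp\psi_1+b.
\]
\end{prop}
\begin{proof}
See Section~\ref{sec:planarproof}.
\end{proof}

We twice use the following \emph{stacking formula}. For a smooth family $\theta_\zeta$ of orientation-preserving diffeomorphisms of $\R^2$, define $\Psi$ by
\begin{equation}\label{stack}
\Psi\big(\theta_\zeta(x'),\zeta\big)=\Big(x',\int_0^\zeta\det D\theta_{\tau}(x')\dif\tau\Big).
\end{equation}
The argument on the left and the expression on the right both have Jacobian $\det D\theta_\zeta$ with respect to $(x',\zeta)$. Hence $\Psi$ preserves volume.

\subsection{Averagings}
An \emph{averaging} supported in a compact set $K$ is a pair of smooth families $\theta^\pm_t(\cdot,x_3)$, $0\le t\le1$, of diffeomorphisms of $\R^2$. They equal the identity for $t=0$ and outside $K$, and satisfy
\begin{equation}\label{jac}
\det D\theta_t^++\det D\theta_t^-=2.
\end{equation}
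Here $D$ acts on $x'$ only. We set $\Av_t\psi=\frac12(\psi\circ\theta^+_t+\psi\circ\theta^-_t)$ and $L=\sup\|(D\theta_t^\pm)^{-1}\|\ge1$.

\begin{lemma}\label{avg}
Let $0<\eta\le1$, and let $B=\nabla^\perp\psi$ near $K$. There are layered moves supported in $K$ whose outcomes tend in $C^\infty$ to $B+\eta\nabla^\perp(\Av_1\psi-\psi)$, with
\[
\limsup(\text{size})\le L\|B\|_{L^\infty(K)},\qquad\limsup(\text{cost})\le2\eta L^2|K|\,\|B\|_{L^\infty(K)}^2.
\]
\end{lemma}
\begin{proof}
Take disjoint open intervals $I^\pm\subset(0,\pi)$ of length $\pi\eta/2$. On them let $h$ be given by translates of one compactly supported bump with values in $[0,1]$. Put $\theta_{t,\zeta}=\theta^\pm_{th(\zeta)}$ for $\zeta\in I^\pm$ and $\theta_{t,\zeta}=\mathrm{id}$ on the rest of $[0,\pi]$. Extend evenly and periodically in $\zeta$.

By \eqref{jac}, $\det D\theta_{t,\zeta}$ has mean one in $\zeta$. So \eqref{stack} defines, for each $x_3$, a volume-preserving isotopy $\Psi_t$ of $\R^2\times\T$ that commutes with $\xi\mapsto-\xi$. Reparametrize time so that it is stationary near $t=0,1$, and let $U$ be its velocity.

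For $\kappa=0$ the solution of \eqref{cell} is $F=\Psi_{t*}(B',0)$. In the layer labelled $\zeta$ we have $F'=(D\theta)^{-1}B'\circ\theta$ and $\mathrm d\xi=\det D\theta\dif\zeta$. Therefore
\[
(\langle F'(1)\rangle,0)=\frac1{2\pi}\int_\T\nabla^\perp(\psi\circ\theta_{1,\zeta})\dif\zeta,\qquad|F'|\le L\|B\|_{L^\infty(K)}\quad\text{on }K.
\]
At each $x$, $F'$ equals $B'$ except for a fraction at most $\eta$ of the values of $\xi$. This bounds the last term of \eqref{cost} as claimed. The $H^k$ energy estimates for \eqref{cell} are uniform in $\kappa\ge0$, so $F$ depends continuously on $\kappa$ in $C^\infty$. Let $\kappa\to0$, and then let $h$ tend to $1$ pointwise on $I^\pm$.
\end{proof}

\subsection{Squeezing}
Call $\rho\in C_c^\infty(W';[0,1])$ a \emph{star cutoff} if it is nonincreasing along the rays from some point $x_0'$. An averaging is \emph{star-shaped} if it is supported in $\operatorname{int}\{\rho=1\}\times\R$ for such a $\rho$.

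\begin{lemma}\label{squeeze}
Given a star cutoff $\rho$, there are $C$ and a compact set $K'\subset W'$ with the following property. For each $0<\alpha<1$ there are $\ell>0$ and an ideal move $\Psi_t$, supported in $K'\times[-1,1]$, such that $|\partial_1\Psi_t|+|\partial_2\Psi_t|\le C$ and
\[
\Psi_1(x)=\big(x_0'+\alpha(x'-x_0'),\ \alpha^{-2}x_3\big)\qquad\text{for }x'\in\operatorname{int}\{\rho=1\},\ |x_3|\le\ell.
\]
\end{lemma}
\begin{proof}
Take $x_0'=0$. The maps $c_t(x')=(1-t(1-\alpha)\rho(x'))x'$, $0\le t\le1$, preserve each ray and have positive radial derivative. They are therefore diffeomorphisms, and their Lipschitz constants are bounded independently of $\alpha$.

Let $0\le\mu\le1$ be an even bump, equal to $1$ near $0$ and supported in $(-p,p)$, where $p<1$. For $|\zeta|\le1$ set $\theta_{t,\zeta}=c_{t\mu(\zeta)}^{-1}$. The function
\[
q_t=\int_{-1}^1(\det D\theta_{t,\zeta}-1)\dif\zeta
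\]
is supported in $\supp\rho$, has zero integral, and tends to zero in $C^\infty$ as $p\to0$.

Fix an even bump $\omega$ supported in $\{1<|\zeta|<2\}$ with integral one. For $|\zeta|\ge1$, Moser's construction \cite{Mos} gives diffeomorphisms $\theta_{t,\zeta}$ with Jacobian $1-\omega(\zeta)q_t$. They are smooth in the parameters, supported in a fixed connected neighbourhood $K'$ of $\supp\rho$, and equal to the identity when $\omega(\zeta)q_t\equiv0$. For $p$ small, depending on $\alpha$, they are $C^1$-close to the identity.

Define $\Psi_t$ by \eqref{stack}. It is the identity for $|\zeta|\ge2$ and has the stated form for $t=1$ and small $|\zeta|$. Its horizontal part $\theta_{t,\zeta}^{-1}$ is Lipschitz in $x'$ uniformly in $\alpha$. Finally, conjugate $\Psi_t$ by a strong contraction of the third coordinate. This makes the horizontal derivatives of its third component smaller than one and preserves the other properties.
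\end{proof}

\subsection{Proof of Proposition~\ref{planar}}\label{sec:planarproof}
Put $f=\psi_1-\psi_0$ and $\psi_s=\psi_0+sf$. Choose $R$ such that $\psi_s=x_2$ outside $D_R$ and $W'\supset\{|x'|\ge R\}$. Then $\partial_2\psi_s>0$ outside $Q=[-R,R]\times[-1,1]\times[-R,R]$.

\subsubsection*{Step 1: an exact representation}
We find finitely many constants $\Lambda_j>0$ and star-shaped averagings $\Av^{j,s}$, smooth in $s$ and with fixed supports, such that
\begin{equation}\label{cone}
\partial_s\psi_s=f=\sum_j\Lambda_j(\Av_1^{j,s}-I)\psi_s.
\end{equation}

We first achieve this near $Q$, where $\psi_s$ may have critical points. Let $Q'=[-R-1,R+1]\times[-\frac32,\frac32]$. Take a cutoff $\chi$ equal to $1$ near $Q$ and supported in the interior of $Q'\times[-R-1,R+1]$. Put $g=\chi(\psi_s+f)$ and fix $N>\sup_{s,x}|\partial_2g|$. The diffeomorphisms
\[
\sigma_t^\pm(x')=(x_1,\,x_2\pm tg/N)
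\]
preserve $Q'$ and satisfy \eqref{jac}.

For large $R_1$ there are area-preserving isotopies $\Theta^\pm_t$, starting at the identity, with
\[
\Theta_1^\pm(x')=(R_1\pm x_1/N,\ \pm Nx_2)\qquad\text{on }Q'.
\]
To obtain them, slide $Q'$ along the strip until it is centred at $(R_1,0)$, apply a path in $SL_2(\R)$, and cut off the stream functions. The supports lie in the union of two rectangles in $W'$ with $(R_1,0)$ in their interiors. A star cutoff for this union is $1-(1-\rho_1)(1-\rho_2)$, where $\rho_1,\rho_2$ are product cutoffs for the rectangles.

Let $0\le\beta\le1$ be a cutoff equal to $1$ on $[-R-1,R+1]$. Then $\theta_t^\pm=\Theta^\pm_{t\beta(x_3)}\circ\sigma^\pm_t$ is a star-shaped averaging $\Av^{0,s}$. Points near $Q$ are sent into the region where $\psi_s=x_2$, so $\psi_s\circ\theta_1^\pm=\pm Nx_2+g$ there. Hence $(\Av_1^{0,s}-I)\psi_s=f$ near $Q$.

The remainder $f-(\Av_1^{0,s}-I)\psi_s$ is supported in a fixed compact subset of $W\setminus Q$. Split it into pieces $\varphi$ supported in small balls in $W\setminus Q$. On the horizontal slices of such a ball there are coordinates $(X,Y)$, smooth in $(s,x_3)$, with $Y=\psi_s$ and $\mathrm dX\wedge\mathrm dY=\mathrm dx_1\wedge\mathrm dx_2$. Let $\tilde\chi$ be a cutoff in the ball, equal to $1$ near $\supp\varphi$, and set
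\[
\theta_t^\pm(X,Y)=\Big(X\pm t\mu\tilde\chi X,\ \ Y+\frac{t^2\varphi}{\Lambda}\mp\frac{t\varphi}{\mu\Lambda}\Big).
\]
These are diffeomorphisms if $\mu>0$ is small and then $\Lambda$ is large. Their mean Jacobian is
\[
1+\frac{t^2}\Lambda\Big(\partial_Y\varphi-\frac{\partial(\tilde\chi X,\varphi)}{\partial(X,Y)}\Big)=1,
\]
and $\Lambda(\Av_1-I)\psi_s=\varphi$. This proves \eqref{cone}.

\subsubsection*{Step 2: thin slabs}
We read \eqref{cone} as a linear ODE for $\psi_s$. Its generator is bounded on $C^k$ of a large closed ball, for every $k$. Fix $k\ge1$ and $0<\alpha<1$, and take $\ell\le1$ as in Lemma~\ref{squeeze} for all the star cutoffs above.

Given $h\in C_c^\infty((0,1);[0,1])$ and $z\in\R$, let $\Av^{j,s,z}$ be the averaging obtained from $\Av^{j,s}$ by replacing $t$ with $t\,h((x_3-z)/\ell)$. It is supported in a slab of thickness $\ell$, its constant $L$ does not increase, and
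\[
\frac1\ell\int_\R(\Av_1^{j,s,z}-I)\dif z=\int_0^1(\Av^{j,s}_{h(\tau)}-I)\dif\tau.
\]
The right side tends to $\Av_1^{j,s}-I$ in operator norm on $C^k$ as $|\{h=1\}|\to1$.

Fix $h$ with $|\{h=1\}|$ close to one, and replace the integral in $z$ by a fine Riemann sum. These sums are uniformly bounded on $C^k$ and converge on smooth functions. Solve the resulting ODE by the Euler scheme, applying the summands one after another. In this way $\psi_1$ is approximated arbitrarily well in $C^k$ by applying to $\psi_0$ a finite product of operators
\begin{equation}\label{factor}
I+\eta_i(\Av_1^{j_i,s_i,z_i}-I),\qquad0<\eta_i\le1,\qquad\sum_i\eta_i\ell\le C.
\end{equation}
All partial products stay $C^k$-close to the path $\psi_s$. Here and below, $C$ is independent of $k$, $\alpha$ and the accuracy.

\subsubsection*{Step 3: the cost}
We realize each factor in \eqref{factor} by three moves. First apply the ideal move of Lemma~\ref{squeeze}, translated to height $z_i$. The field is horizontal in $W$, so only $\partial_1\Psi_t$ and $\partial_2\Psi_t$ enter, and the size is at most $C$. Near the support of the averaging, $\Psi_1$ is affine, keeps the field horizontal and multiplies it by $\alpha$.

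Next apply Lemma~\ref{avg} to the averaging conjugated by this affine map. Conjugation changes neither $L$ nor the volume of the support, which is at most $C\ell$. So the cost is at most $C\eta_i\ell\alpha^2$. Finally, undo the ideal move.

Each such triple is a continuous linear operation on smooth solenoidal fields that are horizontal in $W$, and it preserves this class. Choose the approximations in Lemma~\ref{avg} starting from the last factor and working backwards. The result is a chain of size at most $C$ and cost at most $C\alpha^2$, supported in a fixed ball. Its outcome is as close as we wish to $\nabla^\perp\psi_1+b$ in $C^{k-1}$. Since $k$ and $\alpha$ are arbitrary, the proof is complete.\qed

\section{Local changes at constant helicity}\label{sec:local}

\begin{prop}\label{local}
There are $m\in\mathbb N$, $M>1$ and $\eta_0>0$ with the following property. Let $B$ and $B^*=B+\curl a$ be smooth solenoidal fields on $D_M$, with $a\in C_c^\infty(D_1)$ and
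\[
\int a\cdot(B+B^*)=0,\qquad\|B-e_1\|_{C^m(D_M)}<\eta_0,\qquad\|B^*-e_1\|_{C^m(D_M)}<\eta_0.
\]
Then $B\reach B^*$ with bound $M$.
\end{prop}
\begin{proof}
See Section~\ref{sec:localproof}.
\end{proof}

\subsection{Plugs}
A \emph{plug} is a smooth solenoidal field $B$ on $\R^3$ with $B_1>0$ that equals $e_1$ outside a compact set. Following field lines from the far left defines a volume-preserving diffeomorphism $\Gamma_B$ with $(\Gamma_B)_*e_1=B$ and $\Gamma_B=\mathrm{id}$ for $x_1\ll0$. For $x_1\gg0$ it equals the \emph{scattering map}
\[
g_B(x_1,p)=(x_1+\tau(p),\phi(p)),\qquad p=(x_2,x_3).
\]
Here $\tau\in C_c^\infty(\R^2)$ has zero integral, by conservation of volume. The \emph{holonomy} $\phi$ preserves area. Interpolating linearly between $e_1$ and $B$ shows that $\phi$ belongs to the group $\mathrm{Ham}_c(\R^2)$ generated by compactly supported Hamiltonians. We abbreviate $g_B=(\phi,\tau)$. Placing one plug far downstream of another composes their scattering maps. We call this \emph{concatenation}.

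There are two basic examples.
\begin{itemize}
\item \emph{Hamiltonian plugs} are the fields $e_1+\curl(He_1)$ with $H\in C_c^\infty(\R^3)$. They have $\tau=0$, and $\phi$ is generated by $H$ with $x_1$ as time.
\item \emph{Delay plugs} are the fields $\nabla^\perp\psi$ for which the level set $\{\psi=c\}$ is $\{x_2=c+A(c,x_3)k(x_1)\}$. Here $A\in C_c^\infty(\R^2)$, and $k$ is a bump with integral one and small supremum. Their scattering map is $(\mathrm{id},-\partial_2A)$. We also allow their rotations about the $x_1$-axis.
\end{itemize}
Every $\tau\in C_c^\infty(\R^2)$ with zero integral is the divergence of a compactly supported field. Hence each pair $(\phi,\tau)$ as above is the scattering map of a concatenation of one Hamiltonian plug and two delay plugs.

Let $\mathcal P_n$ be the set of plugs with $B=e_1$ outside $D_n$, $B_1\ge1/n$ and $\|B\|_{C^4}\le n$.

\begin{lemma}\label{equiv}
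Two plugs with the same scattering map are related by an ideal move. If both belong to $\mathcal P_n$, its support and size are bounded in terms of $n$.
\end{lemma}
\begin{proof}
The map $\Phi=\Gamma_{B^*}\circ\Gamma_B^{-1}$ preserves volume, has compact support and takes $B$ to $B^*$. By Cerf's theorem \cite{Cerf}, the group of compactly supported diffeomorphisms of $\R^3$ is connected. By Moser's argument \cite{Mos}, the isotopy from the identity to $\Phi$ can be taken volume-preserving.

For plugs in $\mathcal P_n$, the maps $\Phi^{\pm1}$ have uniformly bounded supports and $C^4$ norms. We can therefore select finitely many of these maps, $\Phi_i$, so that for each $\Phi$ some $\Phi\circ\Phi_i^{-1}$ is very close to the identity in $C^3$. Linear interpolation followed by Moser's correction joins this composition to the identity, with uniform bounds on the support and on the $C^1$ norm. Combine it with a fixed isotopy for $\Phi_i$.
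\end{proof}

The \emph{helicity of a plug} is $\int a\cdot(B+e_1)$, where $a$ is any compactly supported potential of $B-e_1$. It is invariant under ideal moves and additive under concatenation. It vanishes for delay plugs, since one can take $a=(\psi-x_2)e_3$. For Hamiltonian plugs it equals $2\int H$. By Lemma~\ref{equiv}, the helicity of every plug is therefore a fixed nonzero multiple of the Calabi invariant of its holonomy.

We use Banyaga's theorem \cite{Ban}: \emph{an element of $\mathrm{Ham}_c(\R^2)$ has zero Calabi invariant if and only if it is a finite product of commutators in $\mathrm{Ham}_c(\R^2)$.}

\subsection{Commutators}

\begin{lemma}\label{allplugs}
Every plug $B$ of zero helicity satisfies $e_1\reach B$.
\end{lemma}
\begin{proof}
The class of plugs with $e_1\reach B$ is closed under concatenation. Membership depends only on the scattering map, by Lemma~\ref{equiv}. The class contains the delay plugs, by Proposition~\ref{planar} with $W'=\R^2$. By Banyaga's theorem, it suffices to show that it contains a plug with holonomy $\phi_1^{-1}\phi_2^{-1}\phi_1\phi_2$, for any $\phi_1,\phi_2\in\mathrm{Ham}_c(\R^2)$.

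After a dilation, $\phi_i$ is the holonomy of a Hamiltonian plug $e_1+b^i$ with $b^i$ supported in $(-1,1)^3$. Take an odd $g\in C_c^\infty(\R)$ with $g=3$ on $[-3,-1]$. Take $\chi\in C_c^\infty(\R^2)$ equal to $1$ on $[-4,4]^2$ and so slowly varying that $\sup|g|\sup|\nabla\chi|<1$. Set
\begin{gather*}
\psi^\pm=x_2\mp g(x_1)\chi(x_2,x_3),\\
S^\pm=\nabla^\perp\psi^\pm+b^1\big(\cdot-(\mp2,3,0)\big)+b^2\big(\cdot-(\pm2,-3,0)\big).
\end{gather*}
Both $S^\pm$ are plugs. Outside the two cubes, $(\psi^\pm,x_3)$ is constant along field lines. Inside each cube, this pair is the transverse coordinate relative to the centre. Hence $S^+$ has holonomy $\phi_2\phi_1$ and $S^-$ has holonomy $\phi_1\phi_2$.

We claim that $S^+\reach S^-$. Let $k$ be smooth with $k(x_2)=\pm4$ for $\pm x_2\ge1$. Choose $\sigma\in C_c^\infty(\R^2)$ with $\partial_2\sigma(x_2,x_3)=k(x_2)$ on $\supp\chi$, and a bump $\beta$ equal to $1$ near $0$. Apply the time-one flow of
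\[
\nabla^\perp\big(\sigma(x_2,x_3)\beta(x_1/R)\big),\qquad R\gg1.
\]
It translates the two cubes to their positions in $S^-$ and turns $\psi^+$ into a function $\psi_0$. For a small fixed $c>0$,
\[
\psi_0=x_2-g(x_1-k(x_2))\chi\quad\text{if }|x_1|\le cR,\qquad\psi_0=x_2+O_{C^1}(1/R)\quad\text{if }|x_1|\ge cR.
\]
The second formula holds because $\psi^+=x_2$ along the trajectories concerned and the second component of the velocity is $O_{C^1}(1/R)$.

Thus $\partial_2\psi_0>0$ for $|x_2|>1$. Moreover $\psi_0=\psi^-$ whenever $x'$ lies in one of the open squares $\pm\big((1,3)\times(2,4)\big)$. Let $W'$ be the complement of two slightly smaller closed squares. Proposition~\ref{planar} with $\psi_1=\psi^-$ proves the claim.

Finally, place a plug with scattering map $g_{S^+}^{-1}$ downstream of all these moves. Its concatenation with $S^+$ is obtained from $e_1$ by an ideal move. Its concatenation with $S^-$ has the required holonomy.
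\end{proof}

\subsection{Proof of Proposition~\ref{local}}\label{sec:localproof}
We first make Lemma~\ref{allplugs} uniform. Let $\mathcal G$ be the group of pairs $(\phi,\tau)$ supported in $\{|p|\le2\}$, with zero Calabi invariant and $\int\tau=0$. It is a Polish group in the $C^\infty$ topology. The plugs in $\mathcal P_n$ with $e_1\reach B$ with bound $n$ form a closed set. So the set $E_n\subset\mathcal G$ of scattering maps of such plugs is analytic, and in particular has the Baire property.

By Lemma~\ref{allplugs}, the sets $E_n\cap E_n^{-1}$ cover $\mathcal G$, so one of them is nonmeagre. Pettis' theorem \cite[Theorem 9.9]{Kec} states that $A^{-1}A$ contains a neighbourhood of the identity whenever $A$ is nonmeagre and has the Baire property. Thus every element near the identity is a product of two elements of one fixed $E_n$.

Concatenation and Lemma~\ref{equiv} now give $M_0\ge2$ and $m_0$ with the following property. Every plug $B$ of zero helicity that equals $e_1$ outside $D_2$ and is sufficiently $C^{m_0}$-close to $e_1$ satisfies $e_1\reach B$ with bound $M_0$.

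Let $M=5M_0$, and let $B,B^*$ be as in the statement, with $m$ large and $\eta_0$ small. Cutting off a potential of $B-e_1$ gives a plug $\tilde B$ close to $e_1$ that equals $B$ on $D_{4M_0}$. The isotopy $\Gamma^{-1}_{e_1+t(\tilde B-e_1)}$ is close to the identity. Cut off a potential of its velocity outside $D_{3M_0}$. This gives an ideal move $\Phi_t$ in $D_M$, close to the identity in $C^{m_0+1}$, with $\Phi_{1*}B=e_1$ on $D_{2M_0}$.

On this ball, $\Phi_{1*}B^*=e_1+\curl\tilde a$, where $\tilde a\in C_c^\infty(D_2)$ is the push-forward of $a$ as a one-form. By a change of variables, the plug $e_1+\curl\tilde a$ has helicity $\int a\cdot(B+B^*)=0$. It is also close to $e_1$ in $C^{m_0}$. Apply $\Phi_t$, then the chains just obtained, and then undo $\Phi_t$.\qed

\section{Coarse-grained magnetic fields}\label{sec:global}

\begin{prop}\label{global}
Let $\bar B$ be as in Theorem~\ref{hp} and let $\delta>0$. There are a chain $B^{(0)},\dots,B^{(J)}$ in $\Omega$ of cost at most $\delta$, and times $0=s_0<\dots<s_{J+1}=1$, such that
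\[
M_j|K_j|^{1/2}\le\delta,\qquad\|B^{(j)}-\bar B(s)\|_{L^2}\le10\delta\quad\text{for }s_j\le s\le s_{j+1}.
\]
If $\bar B(0)$ is smooth in $\Omega$ with isolated zeros, one may take $B^{(0)}=\bar B(0)$.
\end{prop}

The proof occupies the rest of this section. Proposition~\ref{local} applies only where the field does not vanish, so we first replace $\bar B$ by a path that creates no zeros.

We repeatedly use one consequence of \eqref{hel}. If $\int c\cdot B\neq0$, any small error in $\HH(B)$ is corrected by adding $\sigma\curl c$. The coefficient $\sigma$ is small, depends continuously on the data, and vanishes with the error.

\subsection{Reduction to finite dimensions}
Since the fluxes are constant, $\bar B(s)=\bar B(0)+\curl\bar a(s)$ with $\bar a$ continuous in $H_0(\mathrm{curl})$ and $\bar a(0)=0$. Since $\bar B(s)\not\equiv0$, a partition of unity in $s$ gives a continuous path $c(s)\in H_0(\mathrm{curl})$ with $\int c(s)\cdot\bar B(s)\ge1$.

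By density and transversality, there is $B^\circ\in L^2_\sigma\cap C^\infty(\Omega)$ with isolated zeros, as close to $\bar B(0)$ as we wish. Take $B^\circ=\bar B(0)$ if this is allowed. The open set $\Omega'=\{B^\circ\neq0\}$ is connected. Points have zero $H^1$ capacity, so $C_c^\infty(\Omega')$ is dense in $H_0(\mathrm{curl})$.

Approximate $\bar a$ and $c$ uniformly by paths in a finite-dimensional space $V\subset C_c^\infty(\Omega')$, and use the second to correct the helicity. We obtain a continuous path $A(s)\in V$ with $A(0)=0$ such that $B^\circ+\curl A(s)$ has constant helicity and is within $\delta$ of $\bar B(s)$.

Fix $\chi\in C_c^\infty(\Omega';[0,1])$ equal to $1$ on the supports of all elements of $V$. Fix also $c_0=\rho B^\circ$, where $\rho\ge0$ is a nonzero bump in $\Omega'\setminus\supp\chi$. There is $h_0>0$ with the following property. For a field equal to $B^\circ$ outside $\supp\chi$, any helicity error of size at most $h_0$ is corrected by a multiple of $\curl c_0$ that creates no zeros and has $L^2$ norm at most $\delta$.

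\subsection{Avoiding zeros}
Approximate $A$ closely by a polygonal path. Approximate that by a staircase of $N$ linear steps, each with increment $fe_i$, where $\|f\|_{C^1}\le C/N$ and $\chi=1$ on $\supp f$. For all large $N$, the corresponding fields are within $2\delta$ of $\bar B$, and their helicity error is at most $h_0/2$.

We modify the steps in order. Suppose that the current field $B$ has no zeros in $\Omega'$ and, for definiteness, that the next increment is $fe_3$. Take $\gamma=C'/N$ larger than $\sup|\nabla f|$, and define the horizontal fields
\[
v=\nabla^\perp f,\qquad w=\gamma\chi\,\frac{e_3\times B}{|B|}.
\]
Let $g_\pm\ge0$ be smooth functions on $\T$ with disjoint supports and mean $\frac12$, and put
\[
Y(x,\xi)=g_+(\xi)(v+w)+g_-(\xi)(v-w).
\]
Then $\langle Y\rangle=v$ and $|Y|\le C/N$.

We check that $B+tY\neq0$ in $\Omega'$ for $0\le t\le1$. This is clear where $B_3\neq0$ or $tY=0$. Where $\chi<1$, we have $v=0$ and so $Y\perp B$. In the remaining case $w\perp B$ and $|w|=\gamma>|v|$, so $(B+tY)\cdot w\neq0$.

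Let $Z$ be a periodic primitive of $Y-v$ in $\xi$, with $Z=0$ at $\xi=0$. Replace $fe_3$ by
\[
\tilde a=fe_3+\lambda\,Z(x,x_3/\lambda)\times e_3,\qquad\curl\tilde a=Y(x,x_3/\lambda)+O(\lambda).
\]
For small $\lambda$, the segment $B+t\curl\tilde a$ has no zeros in $\Omega'$. As $\lambda\to0$, the error $\tilde a-fe_3$ tends to zero uniformly. Its curl is bounded by $C/N$ and tends to zero weakly in $L^2$.

Choosing the successive values of $\lambda$ small enough makes these curls almost orthogonal. Their partial sums then have $L^2$ norm at most $CN^{-1/2}$, which is at most $\delta$ for large $N$. The accumulated error in the potential is as small as we wish. By \eqref{hel}, the total helicity error is therefore at most $h_0$, and we correct it with $c_0$.

The result is a path $\hat B(s)=B^\circ+\curl\hat A(s)$, with $\hat A$ continuous in a finite-dimensional subspace of $C_c^\infty(\Omega')$ and $\hat A(0)=0$. It has constant helicity, has no zeros in $\Omega'$, and stays within $4\delta$ of $\bar B$.

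\subsection{Fragmentation}
Let $\mathcal K\subset\Omega'$ be a compact connected set containing the supports of $\hat A$. Cover it by balls $Q_1,\dots,Q_q$ of radius $r$ centred in $\mathcal K$. Order them so that each $Q_i$ with $i<q$ meets some $Q_{i'}$ with $i'>i$. Let $MQ_i$ be the concentric ball of radius $Mr$.

Take $r$ small. After rescaling $Q_i$ to $D_1$, rotating, and dividing by the field strength at the centre, every $\hat B(s)$ is then within $\eta_0/2$ of $e_1$ in $C^m(D_M)$. We may also assume that $MQ_i\Subset\Omega'$ and
\begin{equation}\label{smallball}
2M\|\hat B(s)\|_{L^\infty(MQ_i)}|MQ_i|^{1/2}\le\delta\qquad\text{for all }i,s.
\end{equation}

Take a fine partition of $[0,1]$. For consecutive points $s<s^*$, put $B=\hat B(s)$ and split $\hat A(s^*)-\hat A(s)=\sum_ia_i$ by a fixed partition of unity subordinate to the $Q_i$. Let $c_i=\rho_iB$, where $\rho_i\ge0$ is a fixed nonzero bump in $Q_i\cap Q_{i'}$. For $i=1,\dots,q-1$ in turn, add a multiple of $c_i$ to $a_i$ and subtract it from $a_{i'}$, so that
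\[
\HH\big(B+\curl(a_1+\dots+a_i)\big)=\HH(B).
\]
For $i=q$ this identity holds automatically. As the mesh tends to zero, all $a_i$ tend to zero in $C^\infty$, uniformly in $s$.

We thus obtain a finite list of fields that starts at $B^\circ$ and follows $\hat B$ as closely as we wish. By \eqref{hel}, each consecutive pair satisfies the hypotheses of Proposition~\ref{local} in a rescaled ball $MQ_i$.

We follow the list by induction. Suppose a chain ends at a field $\tilde B$ that differs from one entry by a compactly supported error, as small as we wish in $C^\infty$. Add the next increment $\curl a_i$, together with a tiny correction in $Q_i$ that restores the helicity of $\tilde B$. The smallness conditions of Proposition~\ref{local} are open, so that proposition applies. It extends the chain to one ending as close as we wish to the next entry, at arbitrarily small additional cost.

The list is finite, so the total cost can be kept below $\delta$. By \eqref{smallball}, each move has $M_j|K_j|^{1/2}\le\delta$, and each intermediate field is within $3\delta$ of an entry of the list. Assign to the moves increasing times in the corresponding intervals $(s,s^*)$. This proves Proposition~\ref{global}.\qed

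\section{The resistive equation}\label{sec:real}

We prove Proposition~\ref{real}. The $j$-th move is performed during $[s_jT,s_jT+1]$, and the fluid rests at all other times. For an ideal move, $u^\eps$ is its velocity. For a layered move, put
\[
\lambda=\sqrt{\eps/\kappa},\qquad\Pi=\int_0^\xi(U'-\langle U'\rangle),\qquad U^\lambda=(U'+\lambda\partial_3\Pi,\ U_3).
\]
Then $\Pi$ is periodic and odd in $\xi$, and $U_3=-\partial_1\Pi_1-\partial_2\Pi_2$. Hence $\nabla_\lambda\cdot U^\lambda=0$. With $N_\lambda=\operatorname{diag}(1,1,\lambda)$, define
\[
u^\eps(s_jT+t,x)=N_\lambda U^\lambda(t,x,x_3/\lambda).
\]
This field is solenoidal and bounded uniformly in $\eps$, and $|\nabla u^\eps|\le C\eps^{-1/2}$.

Let $\chi\in C_c^\infty(\Omega;[0,1])$ equal $1$ near $K=\bigcup_jK_j$. We first study the problem on the whole space, with no divergence constraint:
\begin{equation}\label{whole}
\partial_tG+u^\eps\cdot\nabla G-G\cdot\nabla u^\eps=\eps\Delta G\quad\text{in }\R^3,\qquad G(0)=\chi B^{(0)}.
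\end{equation}
The symbol $O_\infty(\cdot)$ denotes a bound in every $H^k$, on $\R^3$ or $\R^3\times\T$.

\subsection{One move}
Suppose that $G(s_jT)=G^\circ=\chi B^{(j-1)}+O_\infty(\eps T)$. For an ideal move, the $H^k$ energy estimates give $G(s_jT+t)=\chi\Phi_{t*}B^{(j-1)}+O_\infty(\eps T)$ for $0\le t\le1$.

For a layered move, let $S_\lambda(t)$ be the solution operator on $\R^3\times\T$ of
\begin{equation}\label{two}
\partial_tF+U^\lambda\cdot\nabla_\lambda F-F\cdot\nabla_\lambda U^\lambda=\kappa\,\nabla_\lambda\cdot\nabla_\lambda F.
\end{equation}
By the chain rule,
\[
G(s_jT+t,x)=\mathbf G_\lambda(t,x,x_3/\lambda),\qquad\mathbf G_\lambda=N_\lambda S_\lambda(t)N_\lambda^{-1}G^\circ.
\]
The diffusion in \eqref{two} has constant coefficients, so the $H^k$ estimates are uniform for $|\lambda|\le1$. The equation is polynomial in $\lambda$. Differentiating it shows that $S_\lambda(t)$ is smooth in $\lambda\in[-1,1]$, with a finite loss of derivatives at each order.

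Write $B=\chi B^{(j-1)}$. The field $(0,0,B_3)$ vanishes near the support of $U^\lambda$ and does not depend on $\xi$. So $S_\lambda(t)$ changes it by $O_\infty(\lambda^2)$. The error in $G^\circ$ contributes $O_\infty(\eps T/\lambda)$ to $\mathbf G_\lambda$. With $F$ the solution of \eqref{cell}, it follows that
\begin{equation}\label{leading}
\mathbf G_\lambda(t)=(\chi F'(t),B_3)+O_\infty(\lambda T).
\end{equation}

This error is too large to be passed to the next move, but its mean is much smaller. Equation \eqref{two} is invariant under $(\lambda,\xi,F_3)\mapsto(-\lambda,-\xi,-F_3)$. Hence, for any fixed datum $G^\circ$, the mean $\langle\mathbf G_\lambda\rangle$ is even in $\lambda$. Thus $\lambda\langle\mathbf G_\lambda\rangle$ is smooth and odd, so $\langle\mathbf G_\lambda\rangle$ extends to a smooth even function of $\lambda$. Its $H^k$ norms, and those of its $\lambda$-derivatives, are bounded by Sobolev norms of the datum.

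For the datum $B$, the value at $\lambda=0$ and $t=1$ is $\chi B^{(j)}$, by \eqref{leading}. Applying these observations separately to $B$ and to the error in $G^\circ$, we get
\[
\langle\mathbf G_\lambda(1)\rangle=\chi B^{(j)}+O_\infty(\eps T).
\]

\subsection{The pauses}
While the fluid rests, $\mathbf G_\lambda$ evolves by the Fourier multiplier
\[
\exp\big(-\kappa t\,(\lambda^2|k'|^2+(\lambda k_3+n)^2)\big),\qquad(k,n)\in\R^3\times\mathbb Z.
\]
The mean changes by $O_\infty(\eps T)$. For $n\neq0$ and $|k|\le1/(2\lambda)$, the multiplier is at most $e^{-\kappa t/4}$. The part with $|k|>1/(2\lambda)$ is smaller than any power of $\lambda$, by \eqref{leading}. Restriction to $\xi=x_3/\lambda$ is bounded from $L^2_xH^1_\xi$ to $L^2$, uniformly in $\lambda$. Therefore, if $C_0$ is large,
\[
G(s_{j+1}T)=\chi B^{(j)}+O_\infty(\eps T)+r_j,\qquad\|r_j\|_{L^2}=O(\eps^J).
\]
After an ideal move, and on the initial interval $[0,s_1T]$, the same holds with $r_j=0$.

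We propagate the remainders $r_j$ separately, by linearity. During a layered move, $N_\lambda^{-1}G$ solves an advection--diffusion system whose zeroth-order matrix is bounded. Hence each move amplifies the energy norm by at most $C\eps^{-1/2}$. So the remainders contribute $o(1)$ to both the $L^2$ norm and the dissipation, and the induction on $j$ closes.

During the $j$-th move, \eqref{leading} or its ideal counterpart gives
\[
\|G-\chi B^{(j-1)}\|_{L^2}\le2M_j|K_j|^{1/2}+o(1).
\]
This persists through the next pause, since the heat flow is an $L^2$ contraction and $\eps T\to0$. Also $\|B^{(j)}-B^{(j-1)}\|_{L^2}\le2M_j|K_j|^{1/2}$.

We turn to the dissipation. By \eqref{leading} and periodic averaging, $\eps\iint(|\nabla G|^2+|\nabla u^\eps|^2)$ over a layered move tends to the first term of \eqref{cost}. Over the following pause it equals the drop of $\frac12\|G\|_{L^2}^2$, which tends to the second term. All other time intervals contribute $o(1)$. Thus the total tends to the cost of the chain.

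\subsection{The boundary}
Let $b$ solve \eqref{ind} with zero velocity and datum $B^{(0)}$, and let $g=e^{\eps t\Delta}(\chi B^{(0)})$ on $\R^3$. Since $\eps T\to0$, both stay within $o(1)$ of their data in $L^2$ and have dissipation $o(1)$. Put
\[
e=B^\eps-b-\chi(G-g),\qquad\mathcal Lv=v\cdot\nabla u^\eps-u^\eps\cdot\nabla v.
\]
Then $e(0)=0$, the field $e$ equals $B^\eps-b$ near $\partial\Omega$, and
\[
(\partial_t-\eps\Delta-\mathcal L)e=\mathcal L(b-g)+\eps[\Delta,\chi](G-g).
\]

The field $b-g$ is bounded in $L^2$ and solves the heat equation with zero datum in a neighbourhood of $K$. The field $G-g$ solves the heat equation with zero datum and a source supported in $K$, of size polynomial in $1/\eps$. By the Gaussian bound on the heat kernel, the right side above is $O(e^{-c/(\eps T)})$ in $L^\infty_tL^2$ for some $c>0$.

Test the equation with $e$. There are no boundary terms, because near $\partial\Omega$ the field $e$ is solenoidal and satisfies the boundary conditions. Gr\"onwall's inequality loses a factor $\exp(C\int\|\nabla u^\eps\|_{L^\infty}+T)\le\exp(C\eps^{-1/2})$. Since $\eps T=C_0\eps|\log\eps|$, this is negligible against the Gaussian factor, and
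\[
\sup_t\|e\|_{L^2}^2+\eps\int_0^T\!\!\int_\Omega|\curl e|^2\to0.
\]
The estimates for $G$ therefore pass to $B^\eps$. Using $|\curl G|^2\le2|\nabla G|^2$, we obtain Proposition~\ref{real}.\qed

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{hp}}
Apply Proposition~\ref{global} with $\delta/40$, and then Proposition~\ref{real}. For every small resistivity $\tilde\eps$ we obtain a solution $(\tilde u,\tilde B)$ on $[0,\tilde T]$, where $\tilde T=C_0|\log\tilde\eps|$. Its distance from $\bar B$ and its dissipation add up to at most $\delta/2$, and $|\tilde u|\le C_1$.

Let $C|\log\eps|\le T\le(C\eps)^{-1}$ with $C$ large. There is a small $\tilde\eps\ge\eps$ with $\tilde\eps\tilde T=\eps T$. Put $\varrho=\eps/\tilde\eps=\tilde T/T\le C_0/C$. Then
\[
u(t)=\varrho\,\tilde u(\varrho t),\qquad B(t)=\tilde B(\varrho t)
\]
solve \eqref{ind} with resistivity $\eps$ on $[0,T]$. The dissipation does not increase, and $|u|\le C_0C_1/C\le\delta/2$.\qed

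\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{only}}

\begin{lemma}\label{connected}
Two fields $B,B^*\in L^2_\sigma$ with the same helicity and fluxes are joined by a continuous path with constant helicity and fluxes, which avoids the zero field except possibly at its ends.
\end{lemma}
\begin{proof}
Write $B^*-B=\curl a$ with $a\in H_0(\mathrm{curl})$, and let $q=\int a\cdot\curl a$. By \eqref{hel}, the field $(1-s)B+sB^*$ has helicity $\HH(B)-qs(1-s)$.

Choose $c_\pm\in C_c^\infty(\Omega)$ with disjoint supports and $\int c_\pm\cdot\curl c_\pm=\pm1$, such that $c_\pm$ and $\curl c_\pm$ are orthogonal to $B$ and $B^*$. These four linear conditions can be met in the span of five disjointly supported fields whose helicities have the same sign. For $\alpha,\beta>0$ with $\alpha^2-\beta^2=q$, the required path is
\[
(1-s)B+sB^*+\sqrt{s(1-s)}\,\curl(\alpha c_++\beta c_-).\qedhere
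\]
\end{proof}

An ideal limit has constant helicity and fluxes, by \eqref{berger} and the continuity of $\HH$ and $P$. Conversely, let $\bar B$ have constant helicity and fluxes. If it avoids the zero field, apply Theorem~\ref{hp} with $T=T_\eps$, and let $\delta\to0$ sufficiently slowly as $\eps\to0$.

Otherwise $\bar B$ lies in the cone $\{\HH=0,\ P=0\}$. It is then a uniform limit of paths in that cone which avoid zero. Indeed, only finitely many of its excursions into $\{\|B\|_{L^2}<\delta\}$ reach zero. Replace each by a path from Lemma~\ref{connected}, normalized to have norm $\delta$. For an excursion containing $s=0$ or $s=1$, use a constant path of norm $\delta$ instead. A diagonal argument completes the proof of Theorem~\ref{main}.

Corollary~\ref{only} follows from Theorem~\ref{main} and Lemma~\ref{connected}.\qed

\subsection{Proof of Corollary~\ref{relax}}
On a simply connected domain, $L^2_\sigma$ has an orthonormal basis with $\curl w_j=\mu_jw_j$, $\mu_j\neq0$ and $|\mu_j|\to\infty$ \cite{YG}. For $B^\circ=\sum c_jw_j$ we have $h:=\HH(B^\circ)=\sum c_j^2/\mu_j$. If $h=0$, take $\bar B(s)=\sqrt{1-s}\,B^\circ$.

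Otherwise, let $\mu_{j_0}$ be the eigenvalue of least modulus with the sign of $h$. Every field of helicity $h$ satisfies $2\EE\ge\mu_{j_0}h$. Define $\bar B(s)=\sum c_j(s)w_j$ by
\[
c_j(s)^2=(1-s)c_j^2+s\,\mu_{j_0}h\,\delta_{jj_0},
\]
keeping the signs of the coefficients. This path has constant helicity and nonincreasing energy, and it ends at a minimizer. By Theorem~\ref{main} it is an ideal limit satisfying \eqref{vanish}.

The pairs $(u^\eps,B^\eps)$ solve MHD with the force
\[
f^\eps=\partial_tu^\eps+u^\eps\cdot\nabla u^\eps-\nu\Delta u^\eps-(\curl B^\eps)\times B^\eps.
\]
By the energy identity, its work over $[t_1,t_2]$ is
\[
\Big[\tfrac12\|u^\eps\|_{L^2}^2+\EE(B^\eps)\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int_\Omega\big(\nu|\nabla u^\eps|^2+\eps|\curl B^\eps|^2\big).
\]
This equals $\EE(\bar B(t_2/T_\eps))-\EE(\bar B(t_1/T_\eps))+o(1)\le o(1)$, uniformly in $t_1<t_2$.\qed

\section{Conclusion}\label{sec:end}

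In the limit of vanishing resistivity, the induction equation imposes on the magnetic field exactly the constraints that Taylor proposed. Any further restriction on relaxation must come from the momentum equation, from finer norms than the energy, or from times of order $|\log\eps|$ or less.

Three questions remain open. The first is whether the logarithm can be removed; it enters only through the pauses of Section~\ref{sec:real}. The second is whether a single continuous velocity can serve for all small $\eps$, as a single rough one does in \cite{DFLM}. The third is whether the force in Corollary~\ref{relax}, which supplies no energy in the limit, can be removed altogether for suitable initial velocities.

\begin{thebibliography}{99}
\bibitem{ABDG} C. Amrouche, C. Bernardi, M. Dauge and V. Girault, Vector potentials in three-dimensional non-smooth domains, \emph{Math. Methods Appl. Sci.} 21 (1998).
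\bibitem{AK} V. I. Arnold and B. A. Khesin, \emph{Topological Methods in Hydrodynamics}, 2nd ed., Springer, 2021.
\bibitem{Bac} G. Backus, A class of self-sustaining dissipative spherical dynamos, \emph{Ann. Physics} 4 (1958).
\bibitem{Ban} A. Banyaga, Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique, \emph{Comment. Math. Helv.} 53 (1978).
\bibitem{Ber} M. A. Berger, Rigorous new limits on magnetic helicity dissipation in the solar corona, \emph{Geophys. Astrophys. Fluid Dyn.} 30 (1984).
\bibitem{Bre} Y. Brenier, Generalized solutions and hydrostatic approximation of the Euler equations, \emph{Phys. D} 237 (2008).
\bibitem{CCL} P. Caro, G. Ciampa and R. Luc\`a, Magnetic reconnection in magnetohydrodynamics, preprint (2022).
\bibitem{Cerf} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.
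\bibitem{CSV} M. Coti Zelati, M. Sorella and D. Villringer, Smooth autonomous fast dynamo action on the three-torus, arXiv:2609.04153.
\bibitem{DFLM} G. Del Nin, D. Faraco, S. Lindberg and F. Mengual, Turbulent dynamos on bounded domains and their generalization to the geometric transport equation, arXiv:2605.20451.
\bibitem{EPP} A. Enciso, J. Pe\~nafiel-Tom\'as and D. Peralta-Salas, H\"older continuous dissipative solutions of ideal MHD with nonzero helicity, arXiv:2507.23749.
\bibitem{EPT} A. Enciso, D. Peralta-Salas and F. Torres de Lizaur, Helicity is the only integral invariant of volume-preserving transformations, \emph{Proc. Natl. Acad. Sci. USA} 113 (2016).
\bibitem{FL} D. Faraco and S. Lindberg, Proof of Taylor's conjecture on magnetic helicity conservation, \emph{Comm. Math. Phys.} 373 (2020).
\bibitem{FLMV} D. Faraco, S. Lindberg, D. MacTaggart and A. Valli, On the proof of Taylor's conjecture in multiply connected domains, \emph{Appl. Math. Lett.} 124 (2022).
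\bibitem{FLS} D. Faraco, S. Lindberg and L. Sz\'ekelyhidi Jr., Magnetic helicity, weak solutions and relaxation of ideal MHD, \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{FH} M. H. Freedman and Z.-X. He, Divergence-free fields: energy and asymptotic crossing number, \emph{Ann. of Math.} 134 (1991).
\bibitem{GG} J.-M. Gambaudo and \'E. Ghys, Enlacements asymptotiques, \emph{Topology} 36 (1997).
\bibitem{GS} M. Giardi and L. Sz\'ekelyhidi Jr., $C^{1/5^-}$ convex integration solutions of ideal MHD, arXiv:2604.12091.
\bibitem{Gro} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.
\bibitem{Kec} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.
\bibitem{Kud} E. A. Kudryavtseva, Helicity is the only invariant of incompressible flows whose derivative is continuous in the $C^1$ topology, \emph{Math. Notes} 99 (2016).
\bibitem{Mos} J. Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965).
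\bibitem{Pet} H. E. Petschek, Magnetic field annihilation, in \emph{The Physics of Solar Flares}, NASA SP-50, 1964.
\bibitem{Tay} J. B. Taylor, Relaxation of toroidal plasma and generation of reverse magnetic fields, \emph{Phys. Rev. Lett.} 33 (1974).
\bibitem{Wol} L. Woltjer, A theorem on force-free magnetic fields, \emph{Proc. Natl. Acad. Sci. USA} 44 (1958).
\bibitem{YHW} A. R. Yeates, G. Hornig and A. L. Wilmot-Smith, Topological constraints on magnetic relaxation, \emph{Phys. Rev. Lett.} 105 (2010).
\bibitem{YG} Z. Yoshida and Y. Giga, Remarks on spectra of operator rot, \emph{Math. Z.} 204 (1990).
\end{thebibliography}

\end{document}
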